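\documentclass[11pt]{amsart}

\usepackage[colorlinks=true]{hyperref}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbf{R}}
\renewcommand{\S}{\mathbf{S}}
\newcommand{\Hy}{\mathbf{H}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\vspan}{\operatorname{span}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\II}{\operatorname{II}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Curvature functions which force symmetry]{The curvature functions which force symmetry\\of closed hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

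\begin{abstract}
Li conjectured that a closed $\C^2$ hypersurface is symmetric if a concave elliptic function $g$ of its principal curvatures is ordered along parallel chords, under a side condition on tangencies. We determine, in every dimension $n\geq2$, the analytic functions $g$ for which this is true, on any convex symmetric cone larger than the positive one. They are exactly the functions of linear combinations of the mean curvatures $\sigma_1,\dots,\sigma_n$. For the quotients $\sigma_m/\sigma_l$, $1\leq l<m<n$, there are even convex counterexamples. The same classification holds in hyperbolic space and in the sphere, which answers another question of Li. The counterexamples are built by corrugation, while symmetry follows from a divergence identity in linear coordinates.
\end{abstract}


\subjclass[2020]{Primary 53C42, 53A07; Secondary 35J60, 52A20, 53C45.}

\keywords{Ordered curvature, Generalized mean curvatures, Curvature quotient, Corrugation, Null Lagrangian, Space form.}

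\maketitle

\section{Introduction}
Alexandrov's sphere theorem \cite{alexandrov} applies equally to all elliptic functions of the principal curvatures. Li--Nirenberg \cite{ln1,ln2} began the study of its counterpart in one direction, where the curvature is only assumed to be ordered along parallel chords, and one looks for a hyperplane of symmetry. Li--Yan--Yao \cite{lyy} solved that problem for the mean curvature $\sigma_1$. Li conjectured that their theorem holds for the higher mean curvatures $\sigma_m$ \cite[Conj.~2]{li}, and indeed for all concave elliptic functions \cite[Conj.~3]{li}. He pointed out that neither conjecture was known for convex hypersurfaces, and also asked what happens in hyperbolic space. Recently Ghomi \cite{ghomi} proved the first conjecture in the convex case. We show that, unlike Alexandrov's theorem, this symmetry principle singles out the mean curvatures.

Throughout, $M\subset\R^{n+1}$, $n\geq2$, is a closed connected embedded $\C^2$ hypersurface, $K$ is the compact region it bounds, and $\kappa=(\kappa_1,\dots,\kappa_n)$ are its principal curvatures, which are positive on spheres. An \emph{elliptic curvature function} is a symmetric function $g$ on an open convex symmetric set $\Gamma\subset\R^n$, with $g_i:=\partial g/\partial\kappa_i>0$ for all $i$. We call $M$ \emph{admissible} if $\kappa(M)\subset\Gamma$, and say that $g$ is \emph{ordered} on $M$ along a direction $e$ if
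\begin{equation}\label{eq:order}
g(\kappa(p))\leq g(\kappa(q))
\end{equation}
for all $p,q\in M$ such that $p$ is reached from $q$ by moving within $K$ in the direction $e$. This alone does not force symmetry, even for curves \cite{ln1}. So Li's conjectures assume one of the following conditions from \cite{ln2,lyy}, where $\pi$ is the projection along $e$. The first implies the second, and holds when $M$ is convex.
\begin{itemize}
\item[(S)] Every tangent hyperplane of $M$ which is parallel to $e$ supports $M$.
\item[(S$'$)] There is $\rho>0$ such that, if $e$ is tangent to $M$ at $p$, then $\pi(p)$ lies on the boundary of an open ball of radius $\rho$ in $\R^n\setminus\pi(K)$.
\end{itemize}
We say that $g$ has the \emph{reflection property} if every admissible $M$ which satisfies \eqref{eq:order} and (S$'$) has a hyperplane of symmetry orthogonal to $e$. We say that $g$ is \emph{variational} if
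$$
g=f\circ P,\qquad P=c_1\sigma_1+\dots+c_n\sigma_n,
$$
where $\sigma_m$ are the elementary symmetric polynomials, $c_m$ are constants, $P$ is elliptic on $\Gamma$, and $f$ is strictly increasing. Let $\Gamma_n:=(0,\infty)^n$.

\begin{theorem}\label{thm:main}
Let $g$ be a real analytic elliptic curvature function on a cone $\Gamma\supsetneq\Gamma_n$. Then $g$ has the reflection property if and only if it is variational.
\end{theorem}

The counterexamples we construct satisfy (S). Thus \cite[Conj.~3]{li} fails in every dimension $n\geq2$, for instance for $g=-\sum e^{-\kappa_i}$. Among homogeneous functions as in the theorem, only multiples of powers of a single $\sigma_m$ have the reflection property. The excluded cone $\Gamma_n$ admits only positively curved hypersurfaces, which were treated by Li--Nirenberg \cite[Thm.~2]{ln2}. Once a principal curvature may vanish, convexity does not rescue the conjecture:

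\begin{theorem}\label{thm:convex}
Let $g$ be as in Theorem \ref{thm:main}, $n\geq3$, and suppose that $g(\,\cdot\,,0)$ is not variational on $(0,\infty)^{n-1}$. Then $g$ is ordered along $e$ on an admissible convex hypersurface which has no hyperplane of symmetry orthogonal to $e$. This applies to $g=(\sigma_m/\sigma_l)^{1/(m-l)}$ on $\Gamma_m:=\{\sigma_1,\dots,\sigma_m>0\}$, for all $1\leq l<m<n$.
\end{theorem}

So Ghomi's theorem does not extend even to $\sigma_2/\sigma_1$ in $\R^4$. In hyperbolic space $\Hy^{n+1}$ and in the sphere $\S^{n+1}$, the role of $e$ is played by a Killing field $\xi\not\equiv0$ which is orthogonal to some totally geodesic hyperplane. The definitions above carry over, as we explain in Section \ref{sec:preliminaries}.

\begin{theorem}\label{thm:spaceforms}
Theorem \ref{thm:main} holds in $\Hy^{n+1}$ and $\S^{n+1}$, for every such $\xi$. Furthermore, in all three space forms, a variational function on any open convex symmetric set $\Gamma$ has the reflection property.
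\end{theorem}

Taking $g=\sigma_m$ on $\Gamma_m$ gives the hyperbolic versions of the Li--Yan--Yao theorem and of \cite[Conj.~2]{li} which Li asked for, along with that conjecture itself. Since we assume ellipticity, the degenerate cases of \cite{ghomi} are not included. Our counterexamples are $\C^2$, which is the class used in \cite{li,lyy,ghomi}; we do not address the classification for smoother hypersurfaces, or for convex surfaces in $\R^3$.

To prove symmetry, we write the difference of the curvatures at the two ends of a chord as a divergence, and test it against the height of the center of the chord. For equal curvatures, and a regular correspondence between the ends, integral formulas of this type go back to Hopf--Voss \cite{hopf-voss} and Voss \cite{voss}; see Katsurada \cite{katsurada} for Riemannian versions. Our cutoff at the boundary of $\pi(K)$ adapts that of Li--Yan--Yao \cite{lyy}. What we add is a flux which interpolates the normals of the two halves of $M$, rather than their graphs, in coordinates where the shape operator is a Jacobian matrix in every space form.

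For the converse, we corrugate the two halves of a slightly asymmetric hypersurface, in the manner of Nash \cite{nash} and Gromov \cite{gromov}, so that $g$ oscillates identically at both ends of each chord. This shifts the mean value of $g$ by an amount which depends on the direction of the waves, unless $g$ is variational. Since the hypersurface is asymmetric, the waves have slightly different directions on the two halves, and we use the difference between the shifts to produce \eqref{eq:order}. The algebraic step here is related to Boillat's characterization of Monge--Amp\`ere equations \cite{boillat}. Section \ref{sec:preliminaries} sets up the coordinates, Section \ref{sec:corrugation} develops the corrugation, and Section \ref{sec:proofs} contains the proofs of the three theorems.

\section{Preliminaries: Linear Coordinates}\label{sec:preliminaries}
We treat the three space forms together. In $\R^{n+1}$ set $\xi:=e$. Realize $\S^{n+1}$ and $\Hy^{n+1}$ as the standard quadrics in $\R^{n+2}$ and $\R^{n+1,1}$. The Killing fields orthogonal to a hyperplane are then given by
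$$
\xi(p)=\langle p,a\rangle b-\langle p,b\rangle a,
$$
for independent vectors $a$, $b$. Let $\pi$ be a linear map onto $\R^n$ with kernel $\vspan\{a,b\}$. Where $\xi\neq0$, the restriction of $\pi$ to the quadric is a submersion whose fibers are the orbits of $\xi$. If $\xi$ generates rotations, we delete a closed half-hyperplane bounded by the axis, and consider only regions $K$ which avoid it. In all cases we obtain coordinates $(x,t)$, with $x=\pi(p)$ in an open set $U\subset\R^n$ and $\xi=\partial_t$, in which the metric is
\begin{equation}\label{eq:metric}
\sum m_{ij}(x)\,dx_i\,dx_j+|\xi|^2(x)\,dt^2.
\end{equation}
The maps $t\mapsto2t_0-t$ are the reflections in the hyperplanes orthogonal to $\xi$. We work in $U\times\R$, and read \eqref{eq:order} and (S$'$) in these coordinates. The letters $c$ and $C$ denote positive constants which may change from line to line.

\begin{lemma}\label{lem:jacobian}
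Let $\nu$ be a $\C^1$ unit vector field which is independent of $t$, with $\langle\nu,\xi\rangle>0$, and set $X(x):=\pi(\nu)\in\R^n$. Then the isomorphism $\pi\colon\nu^\perp\to\R^n$ conjugates the endomorphism $Y\mapsto\nabla_Y\nu$ of $\nu^\perp$ to the Jacobian matrix $DX$.
\end{lemma}

\begin{proof}
On a quadric, the ordinary derivative $D_Y\nu$ differs from $\nabla_Y\nu$ by $\pm\langle Y,\nu\rangle p$. So the two agree when $Y\perp\nu$, as they do in $\R^{n+1}$. Since $\pi$ is linear, $\pi(\nabla_Y\nu)=D_Y(\pi\nu)=DX(\pi Y)$.
\end{proof}

Extend $\sigma_m$ to arbitrary endomorphisms $L$ by $\det(I+sL)=\sum\sigma_m(L)s^m$. For $P=\sum c_m\sigma_m$, define $P'(L)$ by $dP_L(B)=\tr(P'(L)B)$. Then $P'(L)$ is a linear combination of the coefficients of the adjugate of $I+sL$. This has two consequences. Let $\tau$ be a unit vector, and $L_\tau$ be the compression of $L$ to $\tau^\perp$. Then
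\begin{equation}\label{eq:cofactor}
\langle P'(L)\tau,\tau\rangle=\sum c_m\sigma_{m-1}(L_\tau),
\qquad\text{and}\qquad
|P'(L)|\leq C\big(1+|L\tau|\big),
\end{equation}
where $C$ depends only on $P$ and a bound for $L|_{\tau^\perp}$, since minors are affine in each column. The next lemma expresses the familiar divergence structure of $\sigma_m$, cf.\ Reilly \cite{reilly}.

\begin{lemma}\label{lem:divergence}
Let $X_\theta$, $0\leq\theta\leq1$, be a smooth path of $\C^1$ maps from an open subset of $\R^n$ to $\R^n$, and $\dot X_\theta:=\partial X_\theta/\partial\theta$. Then, in the sense of distributions,
$$
P(DX_1)-P(DX_0)=\dive\int_0^1P'(DX_\theta)\dot X_\theta\,d\theta.
$$
\end{lemma}

\begin{proof}
After mollification we may assume that $X_\theta$ is smooth. By Piola's identity, the columns of the adjugate of $I+sDX_\theta$ are divergence free, and hence so are those of $P'(DX_\theta)$. Thus $\dive(P'(DX_\theta)\dot X_\theta)=\tr(P'(DX_\theta)D\dot X_\theta)=\partial_\theta P(DX_\theta)$.
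\end{proof}

Next we record what (S$'$) provides. In $\R^{n+1}$ this is essentially contained in \cite{lyy}. Set $\Omega:=\pi(\inte K)$, and $d(x):=\dist(x,\partial\Omega)$.

\begin{lemma}\label{lem:graphs}
Suppose that $M$ satisfies \textup{(S$'$)}. Then there are $u_0,u_1\in\C^2(\Omega)$ with
$$
\inte K=\big\{(x,t)\mid x\in\Omega,\ -u_0(x)<t<u_1(x)\big\}.
$$
Write $\nabla(t-u_i)=W_i\nu_i$, where $|\nu_i|=1$ and $W_i>0$. Then $W_i$ is integrable on $\Omega$, and
\begin{equation}\label{eq:boundary}
|\nu_1-\nu_0|\leq C\sqrt d,\qquad\qquad 1/W_i\leq C\sqrt d.
\end{equation}
\end{lemma}

\begin{proof}
If $\xi$ is transversal to $M$ at $p$, then $\pi(p)\in\Omega$, and the converse holds by (S$'$). So $\pi\colon M\cap\pi^{-1}(\Omega)\to\Omega$ is a proper local diffeomorphism onto a connected set, and hence is a finite covering. Ordering the sheets by $t$ shows that they are graphs over $\Omega$. There are only two of them, because $\inte K$ is connected. The area element of the graph of $u_i$ is comparable to $W_i\,dx$, so $W_i$ is integrable.

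Let $x\in\Omega$, and $x'\in\partial\Omega$ be a nearest point. Then $\xi$ is tangent to $M$ at a point over $x'$. Let $z$ be the center of the ball given by (S$'$), and set $\Lambda:=|\pi(\cdot)-z|^2-\rho^2$. On $K$ we have $\Lambda\geq0$ and $|\nabla\Lambda|\geq c$, while $\Lambda(p)\leq Cd(x)$ at $p:=(x,u_1(x))$. Let $\mathbf n:=-\nabla\Lambda/|\nabla\Lambda|$, and $\delta:=|\mathbf n-\nu_1|$ at $p$. If $\delta>0$, the unit vector $Y:=(\mathbf n-\nu_1)/\delta$ satisfies $\langle Y,\mathbf n\rangle=-\langle Y,\nu_1\rangle=\delta/2$. Since $M$ is compact and $\C^2$, $\exp_p(sY)\in K$ for $0\leq s\leq c\delta$. Hence
$$
0\leq\Lambda(\exp_p(sY))\leq Cd-cs\delta+Cs^2.
$$
Choosing $s$ to be a small multiple of $\delta$ gives $|\mathbf n-\nu_1|\leq C\sqrt d$. The same argument for the mirror image of $M$ gives $|\mathbf n-\nu_0|\leq C\sqrt d$. Now \eqref{eq:boundary} follows, since $\mathbf n$ is independent of $t$, $\mathbf n\perp\xi$, and $1/W_i=\langle\nu_i,\xi\rangle$.
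\end{proof}

Note that $M$ has a hyperplane of symmetry orthogonal to $\xi$ exactly when $u_1-u_0$ is constant.

\section{The Corrugation}\label{sec:corrugation}
In this section $g$ is an analytic elliptic curvature function on a cone $\Gamma\supset\Gamma_n$. First we check that being variational is a local matter.

\begin{lemma}\label{lem:global}
If $g$ is a function of $P=\sum c_m\sigma_m$ on some nonempty open set, then $g$ is a function of $P$ on $\Gamma$, and is variational.
\end{lemma}

\begin{proof}
By analyticity $dP=\mu\,dg$ on $\Gamma$, for an analytic function $\mu$. Then $d\mu\wedge dg=0$, so $\mu$ is locally a function of $g$. If $\mu$ had a zero, then $P_1$ would vanish on a piece of a level set of $g$. This piece is transversal to the $\kappa_1$-direction, and $P_1$ is independent of $\kappa_1$. So $P_1\equiv0$, and $P$ is constant by symmetry, which is impossible. Thus, after a change of sign, $P$ is elliptic on $\Gamma$.

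Given $\kappa,\kappa'\in\Gamma$, choose $\kappa''\in\Gamma_n$ which exceeds both in every coordinate. On each of the segments from $\kappa''$ to $\kappa$ and $\kappa'$, $g$ is a strictly increasing analytic function of $P$. These two functions agree near $P(\kappa'')$, and hence wherever both are defined. So $g(\kappa)-g(\kappa')$ has the sign of $P(\kappa)-P(\kappa')$.
\end{proof}

Let $A$ be a symmetric operator whose eigenvalues $\kappa\in\Gamma$ are distinct. Then $G(A):=g(\kappa)$ is analytic near $A$, and its gradient $G'(A)$ is positive definite. For a vector $\omega\neq0$ and small $\delta$, the equation
\begin{equation}\label{eq:line}
G\left(A+s\,\frac{\omega\otimes\omega}{\langle G'(A)\omega,\omega\rangle}\right)=G(A)+\delta
\end{equation}
has a unique small solution
$$
s=S(A,\omega,\delta)=\delta+\sum_{k\geq2}a_k(A,\omega)\,\delta^k.
$$
The coefficients $a_k$ are analytic, are invariant under simultaneous rotations of $A$ and $\omega$, and depend on $\omega$ only through the line it spans. They detect variational functions:

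\begin{proposition}\label{prop:rankone}
Let $\kappa_n^0\in\R$, and $\mathcal O\subset\R^{n-1}$ be a nonempty open set such that the points of $\mathcal O\times\{\kappa_n^0\}$ lie in $\Gamma$ and have distinct coordinates. Let $A$ range over the matrices $\diag(\kappa',\kappa_n^0)$, $\kappa'\in\mathcal O$.
\begin{itemize}
\item[(i)] If each $a_2(A,\cdot)$ is constant on $\{\omega_n=0\}$, then, on an open subset of $\mathcal O$, $g(\,\cdot\,,\kappa_n^0)$ is a function of a linear combination of $\sigma_1(\kappa'),\dots,\sigma_{n-1}(\kappa')$.
\item[(ii)] If $a_k(A,\cdot)$ is constant for all $A$ and $k$, then $g$ is variational.
\end{itemize}
\end{proposition}

\begin{proof}
Put $D_{ij}:=(g_i-g_j)/(\kappa_i-\kappa_j)$. Second order perturbation of the eigenvalues gives
$$
-2a_2(A,\omega)\Big(\sum_i g_i\omega_i^2\Big)^2=\sum_{i,j}g_{ij}\,\omega_i^2\omega_j^2+2\sum_{i<j}D_{ij}\,\omega_i^2\omega_j^2.
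$$
Let $\gamma(\kappa')$ denote the constant value of $-2a_2$. Comparing coefficients, we find that on $\mathcal O\times\{\kappa_n^0\}$
\begin{equation}\label{eq:system}
g_{ii}=\gamma g_i^2,\qquad\qquad g_{ij}+D_{ij}=\gamma g_ig_j\quad(i\neq j).
\end{equation}
This holds for $i,j<n$ in case (i), and for all $i,j$ in case (ii). Let $i,j<n$ be distinct. By \eqref{eq:system}, $\partial_iD_{ij}=(g_{ii}-g_{ij}-D_{ij})/(\kappa_i-\kappa_j)=\gamma g_iD_{ij}$. So differentiating \eqref{eq:system} yields
\begin{align*}
g_{iij}&=\gamma_jg_i^2+2\gamma g_ig_{ij},\\
g_{iij}+\gamma g_iD_{ij}&=\gamma_ig_ig_j+\gamma^2g_i^2g_j+\gamma g_ig_{ij}.
\end{align*}
Subtracting, and using \eqref{eq:system} again, we obtain $\gamma_jg_i=\gamma_ig_j$. Thus, after shrinking $\mathcal O$ to a small box, $\gamma$ is a function of $g$; for $n=2$ this is automatic. Let $F$ solve $F''=-\gamma F'$ with $F'>0$, and put $\tilde g:=F\circ g$. Then $\tilde g$ satisfies \eqref{eq:system} with $\gamma=0$. In particular $\tilde g(\,\cdot\,,\kappa_n^0)$ is affine in each variable.

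If a function has the form $\alpha_0+\alpha_1\kappa_i+\alpha_2\kappa_j+\alpha_3\kappa_i\kappa_j$, with coefficients depending on the other variables, then the left side of the second equation in \eqref{eq:system} equals $(\alpha_1-\alpha_2)/(\kappa_i-\kappa_j)$. So that equation, with $\gamma=0$, says that the function is symmetric in $\kappa_i$ and $\kappa_j$. A symmetric polynomial which is affine in each variable is a linear combination of $1$ and the $\sigma_m$. This proves (i).

In case (ii), the left side of \eqref{eq:line} is the same function of $s$ for all $\omega$. Its composition with $F$ is affine when $\omega$ is the first coordinate vector, and hence also when $\omega$ is the last one. So locally $\tilde g=p(\kappa')+(\kappa_n-\kappa_n^0)q(\kappa')$, where $p_{ii}=0$. For the pair $(i,n)$, \eqref{eq:system} reads
$$
(\kappa_i-\kappa_n^0)q_i+p_i-q=0.
$$
Differentiating in $\kappa_i$ gives $q_{ii}=0$. Thus $\tilde g$ is affine in all $n$ variables, and therefore is symmetric by the last paragraph. Lemma \ref{lem:global} now yields (ii).
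\end{proof}

Fix $k\geq2$, and a smooth $1$-periodic function $\psi$ with $\int_0^1\psi=0$ and $\int_0^1\psi^k=1$. By the implicit function theorem, the equation
\begin{equation}\label{eq:shift}
\int_0^1S\big(A,\omega,b+\epsilon\psi(\theta)\big)\,d\theta=0
\end{equation}
defines a smooth function $b=b(A,\omega,\epsilon)=O(\epsilon^2)$ for small $\epsilon$, which we call the \emph{shift}. Suppose that $a_j(A,\cdot)$ is constant for $j<k$. Then $\partial_\omega S=\partial_\omega a_k\,\delta^k+O(\delta^{k+1})$, and differentiating \eqref{eq:shift} gives
\begin{equation}\label{eq:dshift}
\partial_\omega b=-\epsilon^k\,\partial_\omega a_k(A,\omega)+O(\epsilon^{k+1}),
\end{equation}
locally uniformly among such $A$ and in $\omega$. The next lemma realizes the shift on a graph. We regard the second fundamental form $\II$ of a graph, for the upward normal, as a tensor on its domain.

\begin{lemma}\label{lem:corrugation}
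Let $u$ and $\phi$ be smooth functions on an open set $V\subset U$, with $d\phi\neq0$. Let $A$ be the shape operator of the graph of $u$, and $\omega$ be the gradient of $\phi\circ\pi$ along that graph. Suppose that the eigenvalues of $A$ stay in a compact set $\mathcal K\subset\Gamma$ of points with distinct coordinates. Then there are $\epsilon_*,C>0$, depending only on $g$, $\psi$, and $\mathcal K$, with the following property. For every $\epsilon\in\C^\infty_c(V)$ with $0\leq\epsilon\leq\epsilon_*$, there are smooth functions $u^\lambda$, equal to $u$ outside the support of $\epsilon$, such that, as $\lambda\to\infty$, $u^\lambda\to u$ in $\C^1$, and the graphs of $u^\lambda$ satisfy
\begin{gather*}
\II^\lambda=\II+s^\lambda\,d\phi^2+O(1/\lambda),\qquad |s^\lambda|\,|\omega|^2\leq C\epsilon,\\
g(\kappa^\lambda)=G(A)+b(A,\omega,\epsilon)+\epsilon\,\psi(\lambda\phi)+O(1/\lambda).
\end{gather*}
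\end{lemma}

\begin{proof}
Set $s(x,\theta):=S(A,\omega,b+\epsilon\psi(\theta))/\langle G'(A)\omega,\omega\rangle$. This function vanishes where $\epsilon=0$, and has mean zero in $\theta$ by \eqref{eq:shift}. So $s=\partial_\theta^2\hat s$ for a unique periodic function $\hat s$ of mean zero. Put $W:=|\nabla(t-u)|$, and
$$
u^\lambda:=u-\lambda^{-2}\,W\,\hat s(x,\lambda\phi),\qquad\qquad s^\lambda:=s(x,\lambda\phi).
$$
Then $Du^\lambda=Du+O(1/\lambda)$, and $D^2u^\lambda=D^2u-Ws^\lambda d\phi^2+O(1/\lambda)$. Since $\II+D^2u/W$ depends only on $x$ and $Du$, the formula for $\II^\lambda$ follows. So the principal curvatures $\kappa^\lambda$ are within $O(1/\lambda)$ of the eigenvalues of $A+s^\lambda\omega\otimes\omega$, and \eqref{eq:line} gives the last formula.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}--\ref{thm:spaceforms}}\label{sec:proofs}
The first two subsections apply in all three space forms, and together prove Theorems \ref{thm:main} and \ref{thm:spaceforms}. The third proves Theorem \ref{thm:convex}.

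\subsection{Variational functions force symmetry}
Let $P=\sum c_m\sigma_m$ be elliptic on an open convex symmetric set $\Gamma$, and $M$ be an admissible hypersurface satisfying (S$'$) on which $P$ is ordered. With the notation of Lemma \ref{lem:graphs}, set
$$
w:=u_1-u_0,\qquad \alpha:=|\nu_1-\nu_0|,\qquad W:=W_0+W_1.
$$
Since $\nabla w=W_0\nu_0-W_1\nu_1$ and $W_i=1/\langle\nu_i,\xi\rangle$, we have $dw=0$ exactly where $\alpha=0$. Let $N_\theta:=(1-\theta)\nu_0+\theta\nu_1$, which satisfies $\langle N_\theta,\xi\rangle>0$, and define
$$
\nu_\theta:=N_\theta/|N_\theta|,\qquad X_\theta:=\pi(\nu_\theta),\qquad Z:=\int_0^1P'(DX_\theta)\dot X_\theta\,d\theta.
$$
Then $Z$ is a continuous vector field on $\Omega$. By Lemma \ref{lem:jacobian}, $DX_0$ and $DX_1$ are conjugate to the shape operators $A_0$ and $A_1$ of the graphs of $u_0$ and $u_1$. Hence Lemma \ref{lem:divergence} and \eqref{eq:order} give
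\begin{equation}\label{eq:divZ}
\dive Z=P(A_1)-P(A_0)\leq0.
\end{equation}

\begin{lemma}\label{lem:flux}
There is $\alpha_0>0$ such that, wherever $\alpha\leq\alpha_0$, we have $|Z|\leq CWd$ and $dw(Z)\leq0$, where the last inequality is strict if $dw\neq0$.
\end{lemma}

\begin{proof}
If $\alpha=0$, then $Z=0$. So consider a point where $0<\alpha\leq1$. Let $L_\theta$ be the endomorphism $Y\mapsto\nabla_Y\nu_\theta$ of $\nu_\theta^\perp$. By Lemma \ref{lem:jacobian},
$$
Z=\int_0^1\pi\big(P'(L_\theta)\dot\nu_\theta\big)\,d\theta.
$$
We have $0<|\dot\nu_\theta|\leq C\alpha$. Put $\tau:=\dot\nu_\theta/|\dot\nu_\theta|$ and $\Sigma:=\{\nu_0,\nu_1\}^\perp$, so that $\nu_\theta^\perp=\Sigma\oplus\vspan\{\tau\}$. Note that $|N_\theta|L_\theta Y$ is the projection of $(1-\theta)\nabla_Y\nu_0+\theta\nabla_Y\nu_1$ into $\nu_\theta^\perp$.

Any vector $Y$ is the sum of $W_i\langle Y,\nu_i\rangle\xi$ and a vector orthogonal to $\nu_i$. Since $A_i$ and $\nabla_\xi\nu_i=\nabla_{\nu_i}\xi$ are bounded,
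$$
|\nabla_Y\nu_i|\leq C\big(|Y|+W_i|\langle Y,\nu_i\rangle|\big).
$$
Thus $L_\theta$ is bounded on $\Sigma$, and $|L_\theta\tau|\leq C(1+\alpha W)$, because $|\langle\tau,\nu_i\rangle|\leq\alpha$. By \eqref{eq:cofactor} and \eqref{eq:boundary}, $|Z|\leq C\alpha(1+\alpha W)\leq CWd$.

Next identify $\nu_0^\perp$ and $\nu_1^\perp$ with $\nu_\theta^\perp$ by isometries which fix $\Sigma$, and set $A_\theta:=(1-\theta)A_0+\theta A_1$. The compressions of $L_\theta$ and $A_\theta/|N_\theta|$ to $\Sigma$ coincide. The eigenvalues of $A_\theta$ lie in the convex hull of $\kappa(M)$ and its permutations \cite{davis}, which is a compact subset of $\Gamma$. So $\langle P'(A_\theta)\tau,\tau\rangle\geq c$ by ellipticity. Since $|N_\theta|=1+O(\alpha^2)$, \eqref{eq:cofactor} shows that $\langle P'(L_\theta)\tau,\tau\rangle>0$ when $\alpha\leq\alpha_0$, for a suitable $\alpha_0$. Finally, $\nabla w\perp\Sigma$, so
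$$
dw(Z)=\int_0^1|\dot\nu_\theta|\,\langle\nabla w,\tau\rangle\,\langle P'(L_\theta)\tau,\tau\rangle\,d\theta.
$$
For $0<\theta<1$ we have $\langle\nu_0,\tau\rangle<0<\langle\nu_1,\tau\rangle$, and hence $\langle\nabla w,\tau\rangle<0$.
\end{proof}

\begin{proposition}\label{prop:symmetry}
The function $w$ is constant. Consequently, variational functions have the reflection property.
\end{proposition}

\begin{proof}
A sequence along which $w$ tends to its supremum accumulates only at points of $\partial\Omega$, or at critical points of $w$. So $\alpha\to0$ along that sequence, by \eqref{eq:boundary}. Hence there is $w_0<\sup w$ such that $\alpha\leq\alpha_0$ on $\{w>w_0\}$. Put $\chi_\delta:=\min\{1,(d/\delta-1)_+\}$, and test \eqref{eq:divZ} against the compactly supported Lipschitz function $(w-w_0)_+\chi_\delta$. By Lemma \ref{lem:flux},
$$
0\leq-\int_{\{w>w_0\}}\chi_\delta\,dw(Z)\,dx\leq\int_\Omega(w-w_0)_+\,d\chi_\delta(Z)\,dx\leq C\int_{\{0<d\leq2\delta\}}W\,dx.
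$$
The last integral tends to zero with $\delta$, since $W$ is integrable. So $dw=0$ on $\{w>w_0\}$, by Lemma \ref{lem:flux} again. Thus the $\C^1$ function $(w-w_0)_+^2$ is a positive constant on the connected set $\Omega$.
\end{proof}

\subsection{No other function does}\label{subsec:example}
Now let $g$ be analytic, and not variational, on a cone $\Gamma\supsetneq\Gamma_n$. Since $\Gamma$ meets $\partial\Gamma_n$ and $\Gamma+\ol{\Gamma}_n\subset\Gamma$, the cone $\Gamma$ contains every nonnegative vector with at most one zero coordinate. We construct a counterexample in four steps.

\subsubsection*{Step 1: A hypersurface with a vertical wall}
Rescale the metric, and $g$ with it, and make affine changes of $x$ and $t$, so that \eqref{eq:metric} is $\C^1$-close to the Euclidean metric on $\{|x|\leq2,\,|t|\leq5\}$. Let $f_0(t)$ be a smooth even function which vanishes for $|t|\leq3$, with $f_0''>0$ for $|t|>3$, and $f_0(4)=1$. In the Euclidean metric, $\{|x|^2+f_0(t)=1\}$ is convex, and has at most one vanishing principal curvature at each point. So we may assume that
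$$
M_E:=\{E(x)+f_0(t)=1\}
$$
is admissible for all quadratic forms $E$ in an open neighborhood $\mathcal E$ of $|x|^2$.

For $x\neq0$, let $A(E,x)$ be the shape operator over $x$ of the $\xi$-invariant hypersurface $\{E=E(x)\}$. By reflection symmetry $\xi$ is a principal direction, and its principal curvature $\kappa_n^0$ depends only on $x$ and the tangent hyperplane. If we fix $x=(0,\dots,0,1)$, and vary $E=x_n^2+E'(x_1,\dots,x_{n-1})$, then $\kappa_n^0$ is fixed, while the other principal curvatures fill out an open set. So, by Proposition \ref{prop:rankone}(ii), there is a least $k\geq2$ such that $a_k(A(E,x_0),\cdot)$ is not constant, for some $E\in\mathcal E$ and $x_0\in\{E=1\}$ where $A(E,x_0)$ has distinct eigenvalues. Fix these $k$, $E$, $x_0$, and set $p_0:=(x_0,2)$. For $x$ near $x_0$ we have $E/E(x)\in\mathcal E$, so
\begin{equation}\label{eq:minimal}
a_j(A(E,x),\cdot)\ \text{is constant for all $j<k$}.
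\end{equation}

We evaluate $a_k$ and $b$ on a covector by restricting it to the tangent hyperplane, and taking the dual vector. As $\omega'$ ranges over the linear forms in $x$, the covectors $\omega'+dt$ determine a dense set of tangent lines at $p_0$. Hence there are $\omega'$, and an affine function $y(x)$ with $y(x_0)=0$, such that
\begin{equation}\label{eq:direction}
\partial_\omega a_k\big(A(E,x_0),\omega_0\big)[dy]>0,\qquad\text{where }\ \omega_0:=\omega'+dt.
\end{equation}
In particular $dy$ does not vanish on $T_{p_0}M_E$.

Let $A$ be the shape operator of the level set of a function whose first and second coordinate derivatives at $(x,t)$ are $\mathsf p$ and $\mathsf H$, and put
$$
\G(x,\mathsf p,\mathsf H,\omega,\epsilon):=G(A)+b(A,\omega,\epsilon).
$$
This function is smooth near $(x_0,dE,D^2E,\omega_0,0)$. In a small neighborhood of that point, for $\epsilon\geq0$, and covectors $\zeta$ near $dy$,
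\begin{equation}\label{eq:dG}
\begin{gathered}
\partial_{\mathsf H}\G[\zeta\otimes\zeta]\geq c,\\
\partial_\omega\G[\zeta]\leq-c\,\epsilon^k+C\big(|\mathsf p-dE(x)|+|\mathsf H-D^2E|\big).
\end{gathered}
\end{equation}
The first inequality is ellipticity. The second follows from \eqref{eq:dshift}, \eqref{eq:minimal}, and \eqref{eq:direction} when $(\mathsf p,\mathsf H)=(dE(x),D^2E)$, and then in general because $\partial_\omega\G$ is Lipschitz.

\subsubsection*{Step 2: Breaking the symmetry}
Let $N:=2k+6$, let $r>0$ be small, and set $r_j:=2^{-j}r$ for $j\geq0$. From here on $c$ and $C$ are independent of $r$ and $j$. Fix a smooth nondecreasing function $\eta_*$ on $[1/2,1]$ which equals $2^{-N}$ on $[1/2,2/3]$, and $1$ on $[5/6,1]$. Define a staircase function by
$$
\eta(y):=r_j^N\eta_*(y/r_j)\qquad\text{for }\ r_{j+1}\leq y\leq r_j,
$$
with $\eta:=0$ for $y\leq0$, and $\eta:=r^N$ for $y\geq r$. Then $\eta$ is $\C^2$, and is smooth for $y>0$. With $\ol\eta:=\eta+|\eta'|+|\eta''|$, we have
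\begin{equation}\label{eq:eta}
\eta\geq c\,r_j^N,\qquad\text{and}\qquad\ol\eta\leq Cr_j^{N-2}\qquad\text{on }\ [r_{j+1},r_j].
\end{equation}
For $p=(x,t)$ put
$$
\ell:=r-y-|p-p_0|^2,\qquad v:=h(\ell),\qquad \mathcal D:=\{y>0,\ \ell>0\},
$$
where $h(\ell):=e^{-1/\ell}$ for $\ell>0$, $h:=0$ otherwise, and the norm is that of the coordinates. The set $\mathcal D$ lies within $\sqrt r$ of $p_0$. On $\mathcal D$ we have $\ell<r$, the $\C^2$ norm of $v$ tends to zero with $r$, and $\zeta:=-d\ell=dy+O(\sqrt r)$. Furthermore,
\begin{equation}\label{eq:v}
dv=-h'\zeta,\qquad D^2v=h''\,\zeta\otimes\zeta-2h'I,\qquad h''\geq h'/(2\ell^2)>0.
\end{equation}
Define
\begin{align*}
\Phi_0&:=E(x)+\eta(y)\cosh t+f_0(t),\\
\Phi_1&:=E(x)+\eta(y)\cosh(t-v)+f_0(t),
\end{align*}
and $M_i:=\{\Phi_i=1\}$. These hypersurfaces tend to $M_E$ in $\C^2$ as $r\to0$, they coincide outside $\mathcal D$, and $M_0$ is symmetric. The derivative $\partial_t\Phi_i$ has the sign of $t$ if $y>0$ or $|t|>3$, and vanishes otherwise. So both hypersurfaces project onto the closure of the convex domain $\Omega:=\{E+\eta(y)<1\}$, and $\xi$ is tangent to them only over $\partial\Omega$. Let $u_i\colon\Omega\to(0,\infty)$ give the upper half of $M_i$. Then the lower half of $M_1$ is the graph of $-u_0$. Set $\Omega':=\pi(M_1\cap\mathcal D)$, which is open in $\Omega$, and regard $\ell$ and $v$ as functions on $\Omega'$ through the graph of $u_1$. Then
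$$
u_1-u_0=v>0\ \text{ on }\Omega',\qquad\qquad u_1=u_0\ \text{ on }\Omega\setminus\Omega'.
$$
Since $p_0\in M_1$, $\ell(p_0)>0$, and $dy\neq0$ on $T_{p_0}M_1$, the function $y$ takes all small positive values on $\Omega'$. As $\Phi_0$ and $\Phi_1$ have the same $2$-jets outside $\mathcal D$, the two graphs have the same curvatures over $\Omega\setminus\Omega'$.

\subsubsection*{Step 3: Ordering the shifted curvatures}
Let $\Omega_j:=\Omega'\cap\{r_{j+1}<y<r_j\}$. The set
$$
Q_j:=\big\{x\in\Omega'\mid 2/3\leq y/r_j\leq5/6,\ \ell\geq r_j^2\big\}\subset\Omega_j
$$
is compact, since it is the projection of a closed subset of $M_1$. Choose $\epsilon_j\in\C^\infty_c(\Omega_j)$ with $0\leq\epsilon_j\leq r_j$, and $\epsilon_j=r_j$ on $Q_j$. Set
$$
\phi_j(x):=\omega'(x)+\beta_j\,u_0(x),\qquad\qquad\omega_j':=\omega'+\beta_j\,dt,
$$
where $\beta_j:=1$. For later use, we note that all we need below is that $r_j^{N/2}\leq\beta_j\leq1$, and that $\omega_j'$ is close to $\omega_0$. On the graph of $u_0$, the function $\phi_j\circ\pi$ is the restriction of $\omega'(x)+\beta_jt$, while on the graph of $u_1$ it is the restriction of $\omega'(x)+\beta_j(t-v)$. So, for $x\in\Omega'$ with $r_{j+1}\leq y\leq r_j$, the values of $G+b$ on these graphs are
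$$
\G_0:=\G\big(x,d\Phi_0,D^2\Phi_0,\omega_j',\epsilon_j\big),\qquad
\G_1:=\G\big(x,d\Phi_1,D^2\Phi_1,\omega_j'+\beta_jh'\zeta,\epsilon_j\big),
$$
where the derivatives of $\Phi_i$ are taken at $(x,u_i(x))$.

\begin{lemma}\label{lem:strict}
If $r$ is small, then $\G_1<\G_0$ on $\Omega'$.
\end{lemma}

\begin{proof}
On $\mathcal D$ we have $\Phi_1(x,t)=\Phi_0(x,t-v)$. So the chain rule and \eqref{eq:v} give
\begin{align*}
d\Phi_1-d\Phi_0&=O(\ol\eta\,h'),\\
D^2\Phi_1-D^2\Phi_0&=-\eta\sinh(u_0)\,h''\,\zeta\otimes\zeta+O(\ol\eta\,h').
\end{align*}
Here $\sinh(u_0)\geq1$, and both pairs $(d\Phi_i,D^2\Phi_i)$ are within $C\ol\eta$ of $(dE,D^2E)$. Thus the mean value theorem, together with \eqref{eq:dG}, yields
$$
\G_1-\G_0\leq h'\left(C\ol\eta-c\,\frac{\eta}{\ell^2}-c\,\beta_j\epsilon_j^k\right).
$$
There are three cases. If $y/r_j\notin[2/3,5/6]$, then $\ol\eta=\eta$, while $\ell<r$. If $\ell<r_j^2$, then $\eta/\ell^2\geq c\,r_j^{N-4}\geq c\,\ol\eta/r^2$, by \eqref{eq:eta}. Otherwise $x\in Q_j$, and
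$$
\beta_j\epsilon_j^k\geq r_j^{N/2+k}=r_j^{N-3}\geq c\,\ol\eta/r.
$$
In each case one of the negative terms dominates once $r$ is small.
\end{proof}

\subsubsection*{Step 4: Corrugating}
On each $\Omega_j$, apply Lemma \ref{lem:corrugation} to both $u_0$ and $u_1$, with the same $\phi_j$, $\epsilon_j$, and frequency $\lambda_j$. Let $\tilde u_0$ and $\tilde u_1$ be the resulting functions on $\Omega$. The term $\epsilon_j\psi(\lambda_j\phi_j)$ is common to the two graphs. So the values of $g$ on them differ by
$$
\G_1-\G_0+O(1/\lambda_j),
$$
with no error term outside the compact support of $\epsilon_j$. By Lemma \ref{lem:strict}, this difference is negative throughout $\Omega'$ if every $\lambda_j$ is large enough. Let $M$ consist of the graphs of $\tilde u_1$ and $-\tilde u_0$, and the part of $M_1$ over $\partial\Omega$.

We check that $M$ is $\C^2$. Near $p_0$, and near its mirror image, write $M_1$ as a graph over its tangent hyperplane. As $\lambda_j\to\infty$, the $j$th corrugation moves the points and tangent hyperplanes of $M_1$ by $o(1)$, and the shape operator by at most $Cr_j+o(1)$. These data determine the $2$-jet of the graph function smoothly. So, for large $\lambda_j$, the $j$th corrugation adds to that function a compactly supported term with $\C^2$ norm at most $Cr_j$. The supports are disjoint, and $\sum r_j=2r$. Hence $M$ is a $\C^2$ hypersurface, which has the same $2$-jets as $M_E$ where $y\leq0$. For small $r$ it is $\C^2$-close to $M_E$, and so is embedded and admissible.

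We have seen that \eqref{eq:order} holds over $\Omega$. A chord of positive length over $\partial\Omega$ lies in $\{y\leq0,\,|t|\leq3\}$, where $\kappa$ is independent of $t$; so \eqref{eq:order} holds there as well. Since $\Omega$ is convex, and $\xi$ is tangent to $M$ only over $\partial\Omega$, $M$ satisfies (S$'$), and also (S) in the Euclidean case. Finally, $\tilde u_1-\tilde u_0$ vanishes on $\Omega\setminus\Omega'$, but is positive on $\Omega'\cap\{y=r_j\}$. Thus $M$ is not symmetric. Together with Proposition \ref{prop:symmetry}, this proves Theorems \ref{thm:main} and \ref{thm:spaceforms}.\qed

\subsection{The convex case}
To preserve convexity we use waves which run almost horizontally.

\begin{proof}[Proof of Theorem \ref{thm:convex}]
We follow Section \ref{subsec:example} in $\R^{n+1}$, where $\kappa_n^0=0$. By Proposition \ref{prop:rankone}(i), and Lemma \ref{lem:global} applied to $g(\,\cdot\,,0)$, we may choose $E$ and $x_0$ so that $a_2(A(E,x_0),\cdot)$ is not constant on horizontal vectors. As $n\geq3$, the horizontal lines form a connected set. So $k=2$, and \eqref{eq:direction} holds for some $y$ and some horizontal covector $\omega_0=\omega'$. Take $\beta_j:=r_j^{N/2}$. Then $\omega_j'$ is close to $\omega_0$, and the construction goes through unchanged.

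It remains to show that $M$ is convex. For small $r$ we have $D_x^2\Phi_i\geq cI$ and $\partial_t^2\Phi_i\geq\eta/2$. The mixed derivatives are $O(\ol\eta)$, and $\ol\eta\leq Cr\sqrt\eta$ by \eqref{eq:eta}. Hence the second fundamental forms of $M_0$ and $M_1$ satisfy
$$
\II\geq c\big(|dx|^2+\eta\,dt^2\big).
$$
On both graphs over $\Omega_j$ we have $d\phi_j^2\leq C(|dx|^2+\beta_j^2dt^2)\leq C\II$, since $\beta_j^2\leq C\eta$. So Lemma \ref{lem:corrugation} gives $\II^{\lambda_j}\geq(1-Cr_j)\II+O(1/\lambda_j)$, which is positive definite on the support of $\epsilon_j$ for large $\lambda_j$. Thus $\tilde u_0$ and $\tilde u_1$ are concave functions on the convex domain $\Omega$, and $M$ is convex.

For the last assertion, suppose that a homogeneous elliptic function equals $f\circ P$, and let $c_j\sigma_j$ be the term of highest degree in $P$. The direction of $dP$ is constant along rays. Passing to infinity along them shows that $dP$ is parallel to $d\sigma_j$. So the function depends only on $\sigma_j$, and is a multiple of a power of it. The restriction of $(\sigma_m/\sigma_l)^{1/(m-l)}$ to $\kappa_n=0$ is the same quotient in $n-1$ variables. It has degree one, and stays bounded as $\kappa_1\to\infty$, because $l\geq1$. Hence it is not a multiple of any $\sigma_j^{1/j}$, and so is not variational.
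\end{proof}

\end{document}
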